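\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\B}{\mathbb{B}^N}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\ox}{\overline{X}}
\newcommand{\hg}{\hat g}
\newcommand{\mcd}{\mathcal{D}}
\newcommand{\mce}{\mathcal{E}}
\newcommand{\mcf}{\mathcal{F}}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\step}[1]{\medskip\noindent\textsc{#1}}

\begin{document}
\title[Strict inequalities for isoperimetric ratios]{Strict inequalities for weighted and unweighted isoperimetric ratios}
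\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jin and Kim attached a weighted isoperimetric problem to each conformally compact Einstein (CCE) manifold and each $\ga\in(0,1)$. They conjectured that its value exceeds the hyperbolic one on every other such manifold. We prove this conjecture in its whole range, and bound the gap from below by the asymptotic volume ratio.

We then remove the Einstein condition for $\ga=\frac12$, and so prove the conjecture of Hang, Wang, and Yan on the isoperimetric ratio over scalar-flat conformal classes. This part uses the Riemannian Penrose inequality, for which we rely on a recent preprint of Bi and Zhu in dimensions above seven. As a consequence, both variational problems always have smooth extremizers.
\end{abstract}
\maketitle

\section{Introduction}
In many conformally invariant variational problems, an extremizer exists as soon as the value of the problem differs from its value on the model space. The main difficulty is then to prove a strict inequality. This paper does so for the isoperimetric problem of Hang, Wang, and Yan \cite{HWY2} and for its weighted version due to Jin and Kim \cite{JK}.

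Throughout, $N=n+1$, $\omega=|\Sn|$, and $\ox$ is a smooth compact connected $N$-manifold with interior $X$ and nonempty, possibly disconnected, boundary $M$.

\subsection{Isoperimetric ratios over conformal classes}
Let $N\ge3$ and let $g$ be a metric on $\ox$. The class $[g]$ contains a scalar-flat metric exactly when the first Dirichlet eigenvalue $\lambda_1(L_g)$ of the conformal Laplacian is positive. In that case, set
\[\Theta_n(\ox,[g])=\sup\left\{\frac{\Vol_{\tilde g}(\ox)}{\mathrm{Area}_{\tilde g}(M)^{N/n}}:\tilde g\in[g],\ R_{\tilde g}=0\right\}.\]
On the Euclidean ball, the supremum equals $N^{-1}\omega^{-1/n}$ and is attained by the flat metric \cite{HWY}. By \cite[Theorem 1.1]{HWY2}, $\Theta_n(\ox,[g])$ is finite and at least this number, and it is attained if
\begin{equation}\label{eq:hwy}
\Theta_n(\ox,[g])>N^{-1}\omega^{-1/n}.
\end{equation}
Conjecture 1.1 of \cite{HWY2} asserts \eqref{eq:hwy} for every manifold not conformal to the ball. To our knowledge, it has been verified only in the following cases:
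\begin{enumerate}
\item[(i)] $N\ge9$ and $M$ has a nonumbilic point \cite{JX,CJR};
\item[(ii)] $N\ge7$, $M$ is umbilic, and the Weyl tensor is nonzero somewhere on $M$ \cite{JX,CJR};
\item[(iii)] $\ox$ is a Euclidean annulus with small inner radius \cite{GZ}.
\end{enumerate}

Now let $(X,g^+)$ be a CCE manifold with conformal infinity $(M,[\bar h])$, and assume
\begin{equation}\label{eq:spec}
\ga\in(0,1),\qquad n>2\ga,\qquad \lambda_1(-\Delta_{g^+})>\tfrac{n^2}{4}-\ga^2.
\end{equation}
Jin and Kim defined $\Theta_{n,\ga}(X,g^+,[\bar h])$ as the supremum of
\[\mathrm{Area}_{\tilde g}(M)^{-\frac{n+2-2\ga}{n}}\int_X\tilde\rho^{\,1-2\ga}\,dv_{\tilde g}\]
over admissible compactifications $\tilde g=\tilde\rho^2g^+$ with zero weighted scalar curvature; see \eqref{eq:theta} for the analytic form. Write $\Theta^0_{n,\ga}$ for its value on hyperbolic space. They proved in \cite[Theorem 1.6]{JK} that the supremum is finite and at least $\Theta^0_{n,\ga}$, and that it is attained if
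\begin{equation}\label{eq:jk}
\Theta_{n,\ga}(X,g^+,[\bar h])>\Theta^0_{n,\ga}.
\end{equation}
Conjecture 1.9 of \cite{JK} asserts \eqref{eq:jk} whenever the compactification is not conformal to the ball. We know of no earlier result on it for $\ga\ne\frac12$.

\subsection{Main results}
For $o\in X$, define the asymptotic volume ratio
\[\vartheta(o)=\lim_{T\to\infty}\frac{\Vol_{g^+}B(o,T)}{\omega\int_0^T\sinh^nt\,dt}.\]
By the Bishop--Gromov theorem, $\vartheta(o)\le1$, with equality only for hyperbolic space. Our first result settles the conjecture of Jin and Kim.

\begin{theorem}\label{thm:1}
Let $(X,g^+)$ be a CCE manifold satisfying \eqref{eq:spec}. Then, for every $o\in X$,
\begin{equation}\label{eq:main}
\Theta_{n,\ga}(X,g^+,[\bar h])\ge\vartheta(o)^{-\frac{2(1-\ga)}{n}}\,\Theta^0_{n,\ga}.
\end{equation}
In particular, \eqref{eq:jk} holds unless $(X,g^+)$ is isometric to hyperbolic space, and the supremum is always attained.
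\end{theorem}

For $\ga=\frac12$ the weight disappears, and the problem makes sense without an Einstein metric. Our second result settles the conjecture of Hang, Wang, and Yan.

\begin{theorem}\label{thm:2}
Let $N\ge3$ and $\lambda_1(L_g)>0$. Then \eqref{eq:hwy} holds unless $(\ox,g)$ is conformally diffeomorphic to the closed Euclidean ball. In particular, $\Theta_n(\ox,[g])$ is always attained by a smooth scalar-flat metric.
\end{theorem}

\begin{remark}
(1) Theorem \ref{thm:1} uses no positive mass theorem. It also avoids the evaluation of integrals of the extended bubble, which is the obstacle pointed out in \cite{JK}. We do not claim that the exponent in \eqref{eq:main} is optimal.

(2) Theorem \ref{thm:2} uses the Riemannian Penrose inequality, Theorem \ref{thm:rpi} below. This is a published theorem for $N\le7$. For $N\ge8$ we take it from the preprint \cite{BZ}. It is not needed if $M$ has a nonumbilic point, or if $N\ge5$ and the Weyl tensor is nonzero somewhere on $M$, because Proposition \ref{prop:local} then applies.
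\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:back} collects the results that we quote. Section \ref{sec:cce} proves Theorem \ref{thm:1} by transplanting the hyperbolic extremizer with the distance from $o$. Test functions built from this distance were used to compare $\vartheta$ with Yamabe-type constants in \cite{DJ,LQS,WZ}.

Section \ref{sec:green} derives an inequality for Green's functions from the Penrose inequality. For $N=3$ it is a case of the inequality for zero area singularities, which Bray and Jauregui \cite{BJ} deduced from Bray's conformal conjecture. That conjecture was studied in \cite{Ja}, and in \cite{Ku} under a boundedness assumption. We prove an approximate version, which suffices, by a fixed point argument. The deduction from it follows \cite{BJ}.

Sections \ref{sec:exp} and \ref{sec:proof} prove Theorem \ref{thm:2}. The division into a local and a global case is the one familiar from the Yamabe problem \cite{Sc}. The correction of the bubble by a vector field is an idea of Brendle \cite{Bre}; see also \cite{BC}. The multiplier $(1-|y|^2)/2$ appears in the work of Miao and Tam \cite{MT} on the volume functional. Appendix \ref{sec:app} contains the linear estimates.

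\section{Background}\label{sec:back}
We write
\[\sigma=\frac n2-\ga,\qquad p=\frac n\sigma,\qquad q=\frac{n+2-2\ga}{\sigma}.\]
From Section \ref{sec:green} on, $\ga=\frac12$, so that $\sigma=\frac{N-2}{2}$, $p=\frac{2n}{N-2}$, and $q=\frac{2N}{N-2}$.

\subsection{The weighted ratio}
Assume \eqref{eq:spec}, and let $\rho$ be the geodesic defining function of $\bar h$. By \cite[Propositions 2.3, 2.4, and 3.2(d)]{JK}, each positive $f\in C^\infty(M)$ determines a positive solution $u_f$ of $\Delta_{g^+}u+\sigma(n-\sigma)u=0$ such that $\rho^{-\sigma}u_f$ extends continuously to $\ox$ with boundary value $f$. Lemma 3.6 of \cite{JK} states that
\begin{equation}\label{eq:theta}
\Theta_{n,\ga}(X,g^+,[\bar h])=\sup_f\frac{\int_Xu_f^q\,dv_{g^+}}{\big(\int_Mf^p\,dv_{\bar h}\big)^{q/p}}.
\end{equation}
On hyperbolic space, let $t$ be the distance from the origin, $\rho=e^{-t}$, and $\bar h=\frac14g_{\Sn}$. By \cite[Corollary 1.3]{JK}, $f=1$ is a maximizer. Its extension $\phi(t)>0$ satisfies
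\[\phi''+n\coth t\,\phi'+\sigma(n-\sigma)\phi=0,\qquad\phi'(0)=0,\qquad e^{\sigma t}\phi(t)\to1\ \text{ as }t\to\infty.\]
The equation shows that $\phi'<0$ for $t>0$. Moreover,
\begin{equation}\label{eq:model}
\Theta^0_{n,\ga}=(2^{-n}\omega)^{-q/p}\,\omega\int_0^\infty\phi^q\sinh^nt\,dt.
\end{equation}

\subsection{The unweighted ratio}
Let $L_g=-\Delta_g+\frac{\sigma}{2n}R_g$ with $\ga=\frac12$, and assume $\lambda_1(L_g)>0$. For a solution of $L_gu=0$ on $\ox$, put
\[V(u)=\int_X|u|^q,\qquad A(u)=\int_M|u|^p,\qquad\mce(u)=V(u)-\frac\omega N-\frac{A(u)-\omega}{n}.\]
Then $\Theta_n=\sup V/A^{N/n}$. By the maximum principle, sign-changing solutions may be admitted. Taylor's formula shows that \eqref{eq:hwy} holds if there are solutions $u_\ep$ such that, as $\ep\to0$,
\begin{equation}\label{eq:crit}
\mce(u_\ep)>0,\qquad A(u_\ep)\to\omega,\qquad(A(u_\ep)-\omega)^2=o(\mce(u_\ep)).
\end{equation}

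\subsection{The Riemannian Penrose inequality}
\begin{theorem}\label{thm:rpi}
Let $Z$ be a complete one-ended asymptotically flat $N$-manifold with compact boundary, nonnegative scalar curvature, and ADM mass $m$. Let $\Sigma$ be a compact, locally area-minimizing boundary in the interior of $Z$ that encloses $\pa Z$ and is its own outermost minimizing enclosure. Then $m\ge\frac12(|\Sigma|/\omega)^{(N-2)/n}$.
\end{theorem}
For $N\le7$, $\Sigma$ is smooth, and the theorem is due to Bray \cite{Br} and Bray--Lee \cite[Theorem 1.4]{BL}. For $N\ge8$, $\Sigma$ may be singular, and the theorem is contained in \cite[Theorem 1.2]{BZ}; see also \cite{OA}.

\section{Results on CCE manifolds}\label{sec:cce}
\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $t=d_{g^+}(o,\cdot)$ and $\tau=-\log\rho$.

\step{Step 1: The distance at infinity.} We claim that $t-\tau$ converges uniformly at $M$ to a Lipschitz function $b$; cf. \cite{DJ,LQS}. For $\tau\ge\tau_0$, with $\tau_0$ large, we have $g^+=d\tau^2+e^{2\tau}h_\tau$ and $\nabla^2\tau=(1+O(e^{-\tau}))(g^+-d\tau^2)\ge0$. We may assume that $o$ lies outside this collar.

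Consider a unit speed minimizing geodesic from $o$ to a point of the collar. After its last passage through $\{\tau=\tau_0\}$, we have $\dot\tau\ge0$ by convexity, and
\[\frac{d}{dt}(1-\dot\tau^2)=-2\dot\tau\,(1+O(e^{-\tau}))(1-\dot\tau^2).\]
Hence $1-\dot\tau^2\le Ce^{-2\tau}$. Wherever $t$ is differentiable, $\dot\tau=\pa_\tau t$. It follows that $|\pa_\tau(t-\tau)|\le Ce^{-2\tau}$ and that the tangential gradient of $t-\tau$ is bounded with respect to $h_\tau$. This proves the claim.

Put $f=e^{-\sigma b}$. Then $\rho^{-\sigma}\phi(t)\to f$ uniformly at $M$, and
\[\Vol B(o,T)=(1+o(1))\frac{e^{nT}}{n}\int_Me^{-nb}\,dv_{\bar h}.\]
Therefore $\vartheta(o)>0$ and
\begin{equation}\label{eq:area}
\int_Mf^p\,dv_{\bar h}=2^{-n}\omega\,\vartheta(o).
\end{equation}

\step{Step 2: Comparison.} Since $\Ric_{g^+}=-ng^+$, we have $\Delta t\le n\coth t$ in the sense of distributions. As $\phi'\le0$, this gives $\Delta\phi(t)+\sigma(n-\sigma)\phi(t)\ge0$. Let $F>f$ be smooth on $M$. The quotient $z=\phi(t)/u_F$ satisfies $\dv(u_F^2\nabla z)\ge0$ weakly, and $z<1$ near $M$. By the maximum principle, $u_F\ge\phi(t)$ in $X$.

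The Bishop--Gromov theorem gives $\Vol B(o,T)\ge\vartheta(o)\,\omega\int_0^T\sinh^n$ for all $T$. Hence
\[\int_Xu_F^q\,dv_{g^+}\ge\int_0^\infty(-\phi^q)'(T)\Vol B(o,T)\,dT\ge\vartheta(o)\,\omega\int_0^\infty\phi^q\sinh^nt\,dt.\]
Let $F\to f$ uniformly. From \eqref{eq:theta}, \eqref{eq:model}, and \eqref{eq:area} we obtain $\Theta_{n,\ga}\ge\vartheta(o)^{1-q/p}\Theta^0_{n,\ga}$, which is \eqref{eq:main}. The supremum is attained by \cite[Theorem 1.6]{JK} if $\vartheta(o)<1$, and by \cite[Corollary 1.3]{JK} otherwise.
\end{proof}

\section{An inequality for Green's functions}\label{sec:green}
From now on, $N\ge3$, $\ga=\frac12$, and $\lambda_1(L_g)>0$.

\begin{prop}\label{prop:green}
Suppose that $g$ is Euclidean in coordinates $y$ centered at $o\in X$. Let $G=|y|^{2-N}+a+O(|y|)$ be the Dirichlet Green's function of $L_g$ with pole $o$. Let $u_*$ solve $L_gu_*=0$, with boundary value a positive multiple of $|\nabla G|^{(N-2)/N}$. Then
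\[u_*(o)^2\ge-a\,(A(u_*)/\omega)^{2/p}.\]
\end{prop}

Let $Z=\ox\setminus\{o\}$ and $\hg=(G+u_*)^{2/\sigma}g$. This metric is scalar-flat, and it is asymptotically flat in the coordinates $z=y/|y|^2$. The Penrose inequality sees only the least area that encloses $M$. The next lemma makes this area almost equal to that of $M$.

\begin{lemma}\label{lem:encl}
For each $\delta\in(0,\frac12)$ there is a positive $\hg$-harmonic function $u\in C^0(Z)$, tending to $1$ at infinity, with the following property. In the metric $u^{2/\sigma}\hg$, the outermost minimizing enclosure $\Sigma$ of $M$ is disjoint from $M$, and $|\Sigma|\ge(1-\delta)|M|-\delta$.
\end{lemma}

\begin{proof}
Integrals are taken with respect to $\hg$. Let $\nu$ be the unit normal of $M$ pointing into $Z$, and let $H=\dv_M\nu$. Where $u$ is smooth, the mean curvature of $M$ for $u^{2/\sigma}\hg$ has the sign of $H+p\,\pa_\nu u/u$. Fix $\Lambda>\max|H|/p$. The constants $\theta\in(0,1)$ and $K,T>0$ will be chosen below.

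\step{Step 1: A fixed point.} The set
\[\mathcal C=\{(\chi,\varphi)\in L^2(M)^2:0\le\chi\le1,\ 0\le\varphi\le T\}\]
is convex, weakly compact, and weakly metrizable. For $(\chi,\varphi)\in\mathcal C$, let $u$ be the harmonic function tending to $1$ at infinity that satisfies, weakly,
\[-\pa_\nu u+K(1-\chi)u=\Lambda\varphi\quad\text{on }M.\]
Comparison with the solutions for $(0,0)$ and $(1,T)$ bounds $u$ between positive constants. Thus $\pa_\nu u$ is bounded, and $u$ is bounded in $C^{1/2}$. Consequently, $u$ depends continuously on $(\chi,\varphi)$ from the weak topology to the uniform one.

For $\tau\in[0,1]$ and $v\in BV_{\rm loc}$ with $0\le v\le1$ and $v=1$ near infinity, set
\[J_\tau(v)=\int_{Z\setminus M}u^p|Dv|+\tau\int_Mu^pv.\]
For a set $F$, $J_1(1_F)$ is the area of $\pa F$ in the metric $u^{2/\sigma}\hg$, including the part on $M$. Both $J_0$ and $J_1$ are lower semicontinuous, hence so is $J_\theta=\theta J_1+(1-\theta)J_0$. Large coordinate spheres are strictly mean convex, uniformly on $\mathcal C$. So minimizers of $J_\theta$ and $J_1$ exist, and they equal $1$ outside a fixed compact set.

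Assign to $(\chi,\varphi)$ the nonempty convex set
\[\{(v|_M,\min\{u,T\}):v\text{ minimizes }J_\theta\}\subset\mathcal C.\]
This map has closed graph. Indeed, let $u_j\to u$ uniformly, and let $v_j$ be corresponding minimizers. Along a subsequence, $v_j$ converges in $L^1_{\rm loc}$ to a minimizer $v$ for $u$, and $J_\theta(v_j)\to J_\theta(v)$. Since $0<\theta<1$, lower semicontinuity forces $J_0(v_j)\to J_0(v)$. The convergence is therefore strict in $BV$, and the traces converge in $L^1(M)$ \cite[Theorem 3.88]{AFP}.

The Kakutani--Fan--Glicksberg theorem \cite{Gl} now yields $u$ and a minimizer $v$ of $J_\theta$ such that
\begin{equation}\label{eq:fix}
-\pa_\nu u+K(1-\chi)u=\Lambda\min\{u,T\},\qquad\chi=v|_M.
\end{equation}

\step{Step 2: The area bound.} Let $e$ be harmonic, equal to $1$ on $M$, and $0$ at infinity. Put $C_0=-\int_M\pa_\nu e$. Testing $\Delta u=0$ with $u^{p-1}-1$ and using Green's formula, we get
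\[\int_M(-\pa_\nu u)u^{p-1}\ge\int_M(-\pa_\nu u)=\int_M(u-1)(-\pa_\nu e)\ge-C_0.\]
With $|M|=\int_Mu^p$, equation \eqref{eq:fix} gives $K\int_M(1-\chi)u^p\le\Lambda|M|+C_0$. Therefore
\begin{equation}\label{eq:J}
\min J_1\ge J_\theta(v)\ge\theta\int_M\chi u^p\ge\theta\Big(1-\frac\Lambda K\Big)|M|-\frac{C_0}{K}\ge(1-\delta)|M|-\delta,
\end{equation}
once $\theta$ is close to $1$ and $K$ is large. These choices do not depend on $T$.

\step{Step 3: Removal of the truncation.} Let $\ell=\|u\|_{L^p(M)}$. The Poisson representation gives $u\le1+C\ell|z|^{2-N}$ for $|z|\ge R_0$. The sphere $|z|=R_0+\ell^{1/(N-2)}$ is a competitor, so $\min J_1\le C(1+\ell^{p/2})$. By \eqref{eq:J}, $\ell$ is bounded independently of $T$, and hence so is the $L^p$ norm of $u$ in a collar of $M$. Since $-\pa_\nu u\le\Lambda u$, Moser iteration bounds $\sup_Mu$ independently of $T$. We fix $T$ above this bound, so that $\min\{u,T\}=u$ in \eqref{eq:fix}.

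\step{Step 4: Absence of contact.} Among the sets that minimize $J_1$, let $F$ have the least volume inside a large sphere. Its boundary $\Sigma$ is the outermost minimizing enclosure of $M$. By the coarea formula, $F_\lambda=\{v>\lambda\}$ minimizes $J_\theta$ for a.e. $\lambda\in(0,1)$. Submodularity of the perimeter gives
\[J_\theta(1_{F\cup F_\lambda})+J_1(1_{F\cap F_\lambda})\le J_\theta(1_{F_\lambda})+J_1(1_F).\]
Thus $F\cap F_\lambda$ minimizes $J_1$, and so $F\subset F_\lambda$ up to a null set.

Suppose that some $\xi\in M$ lies in the support of $1_F$. Extend $Z$ slightly across $M$. Since $M$ is smooth, intersecting a competitor in a ball of radius $r$ with $Z$ increases its perimeter by at most $Cr^N$. Since $u\in C^{1/2}$, $F$ is then an almost minimizer of perimeter in the extension, with error $Cr^{n+1/2}$. Its blow-ups at $\xi$ are nontrivial minimizing cones \cite{Ta} contained in a half-space. Each of them is that half-space \cite[Theorem 15.5]{Gi}. Hence
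\begin{equation}\label{eq:dens}
|(Z\cap B_r(\xi))\setminus F|=o(r^N).
\end{equation}

Let $E=Z\setminus F_\lambda$ and $m(r)=|E\cap B_r(\xi)|$. Let $P(r)$ and $a(r)$ be the areas of the parts of $\pa E\cap B_r(\xi)$ in $Z\setminus M$ and on $M$, respectively. Compare $F_\lambda$ with $F_\lambda\cup B_r(\xi)$, and apply the divergence theorem to $\nabla d(\cdot,M)$ on $E\cap B_r(\xi)$. For a.e. small $r$, this gives
\[P\le(1+Cr^{1/2})(\theta a+m'),\qquad a\le P+m'+Cm.\]
As $\theta<1$, the whole perimeter of $E\cap B_r(\xi)$ is at most $C(m'+m)$. The isoperimetric inequality yields $m^{n/N}\le Cm'$ for small $r$. So $m(r/2)>0$ implies $m(r)\ge cr^N$, with $c$ independent of $\lambda$. By \eqref{eq:dens} and $F\subset F_\lambda$, there is a ball around $\xi$ in which $E$ is null for a.e. $\lambda$. Thus $\chi=1$ near $\xi$.

By \eqref{eq:fix}, $\pa_\nu u=-\Lambda u$ near $\xi$. Hence $u$ is smooth there, and $M$ has negative mean curvature for $u^{2/\sigma}\hg$ near $\xi$. Work in this metric, and let $\varrho=d(\cdot,M)+\ep|x'|^2$, where $x'$ are coordinates on $M$ centered at $\xi$. For small $\ep$, the field $\mathbf n=\nabla\varrho/|\nabla\varrho|$ has negative divergence near $\xi$. For a generic small cap $D=\{\varrho<\ep'\}$, the divergence theorem gives
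\[J_1(1_{F\setminus D})\le J_1(1_F)+\int_{F\cap D}\dv\mathbf n<J_1(1_F),\]
a contradiction. So $\Sigma\cap M=\emptyset$, and \eqref{eq:J} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:green}]
Set $B=u_*(o)(A(u_*)/\omega)^{-1/p}$, and take $u$ from Lemma \ref{lem:encl}. Then $u(G+u_*)=G+u'$, where $u'$ solves $L_gu'=0$ in all of $X$. The metric $u^{2/\sigma}\hg=(G+u')^{2/\sigma}g$ is scalar-flat. Its mass is $2(a+u'(o))$, and $|M|=A(u')$.

By Green's formula, $u'(o)$ is a fixed multiple of $\int_M|\nabla G|u'$. Since $p-1=\frac{N}{N-2}$, the function $u_*$ gives equality in H\"older's inequality for this integral. Hence $u'(o)\le B\ell$, where $\ell=(A(u')/\omega)^{1/p}$. Theorem \ref{thm:rpi} now gives
\[a+B\ell\ge\tfrac14(|\Sigma|/\omega)^{2/p}\ge\tfrac14(1-\delta)^{2/p}\ell^2-\tfrac14(\delta/\omega)^{2/p}.\]
Minimizing over $\ell$ and letting $\delta\to0$, we obtain $a\ge-B^2$.
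\end{proof}

\section{Expansion at a boundary point}\label{sec:exp}
\subsection{Normalized charts}
Fix $\xi_0\in M$. A \emph{chart of order $d\ge1$} consists of boundary coordinates $\{|x|<2,\ x_N\ge0\}$ centered at $\xi_0$ and a representative $g$ of the conformal class with $g=e^k$ in these coordinates. Here $k$ is symmetric and trace-free, and $k=O(|x|^d)$. Let $k^{(d)}$ be the part of degree $d$ of its Taylor series, and let
\[\mcd Y=\nabla Y+\nabla Y^T-\tfrac2N(\dv Y)I\]
be the conformal Killing operator.

Charts of order $1$ exist. Suppose that $k^{(d)}=\mcd Y$ for a polynomial field $Y$ that is homogeneous of degree $d+1$ and tangent to $\{x_N=0\}$. Then the substitution $x\mapsto x-Y(x)$, a dilation, and a conformal change produce a chart of order $d+1$. Hence one of the following holds at $\xi_0$:
\begin{enumerate}
\item[(I)] there is a chart of order $d\le\frac n2$ in which $k^{(d)}$ is not of this form;
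\item[(II)] there is a chart of order $d>\frac n2$.
\end{enumerate}

Fix a radial cut-off $0\le\zeta\le1$, equal to $1$ for $|x|\le\frac12$ and supported in $|x|<1$. Let $\zeta_\delta=\zeta(x/\delta)$, extended by zero to $\ox$. For small $\ep\ge0$, put
\[s=s_\ep=\zeta_2|x+\ep e_N|+1-\zeta_2.\]
We write $\varphi=O'(s^b)$ if $|\nabla^j\varphi|\le C_js^{b-j}$ for all $j\ge0$, uniformly in $\ep$. Lemma \ref{lem:lin} solves the Dirichlet problem in this class for $-n<b<1$.

\subsection{An identity for $\mce$}
For $\ep>0$, the M\"obius map
\[y=\frac{2\ep(x+\ep e_N)}{|x+\ep e_N|^2}-e_N\]
sends the half-space onto $\B$, and $\ep e_N$ to $0$. Let
\[U=(2\ep/s^2)^\sigma,\qquad r=|y+e_N|,\qquad w=\tfrac12(1-|y|^2)\le r.\]
For $|x|\le1$ we have $r=2\ep/s$, $w=2\ep x_N/s^2$, and $|dy|/r=|dx|/s$. There, $U^{2/\sigma}g=e^{\bar k}$ in the $y$ coordinates, where $\bar k$ is $k$ transported as a field of endomorphisms. In particular, $|\nabla_y^j\bar k|\le Cs^dr^{-j}$.

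For a trace-free $k$ and a function $v$, define densities on $\B$ and $\Sn$ by
\[\fl(k,v)=|1+v|^q-1-\frac w\sigma L_{e^k}(1+v),\qquad\fb(k,v)=\frac1n\Big(1-|1+v|^p\sqrt{(e^{-k})_{\nu\nu}}\Big),\]
where $\nu$ is the outer normal. Let $\fl_j$ and $\fb_j$ be their parts of degree $j$ in $(k,v)$. We always write $\beta=v/\sigma$. Since $\nabla^2w=-I$, we find
\begin{equation}\label{eq:linpart}
\begin{aligned}
\fl_1&=N\beta+w\Delta\beta-\tfrac1{2n}w\,\pa_i\pa_jk_{ij}=\dv\mcf[w],\\
\fb_1&=-\beta+\tfrac1{2n}k_{\nu\nu}=-\mcf[w]\cdot\nu,
\end{aligned}
\end{equation}
where
\[\mcf[w]=w\nabla\beta-\beta\nabla w-\tfrac1{2n}(w\dv k-k\nabla w).\]

Let $u=U(1+v)$ solve $L_gu=0$, with $v=O'(s^\alpha)$ and $0<\alpha\le d$. Then $L_{e^{\bar k}}(1+v)=0$ for $|x|\le1$. Let $\eta=\zeta_\delta$ with $\ep\le\delta\le\frac12$. As a function of $y$, it vanishes near $-e_N$, and $1-\eta$ is supported in $\{r\le C\ep/\delta\}$. Integrating the linear terms \eqref{eq:linpart} by parts, we obtain
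\begin{equation}\label{eq:id}
\mce(u)=\int_{\B}\eta(\fl-\fl_1)+\int_{\Sn}\eta(\fb-\fb_1)+\mathcal M_\delta+O_\delta(\ep^N).
\end{equation}
Here the densities are evaluated at $(\bar k,v)$, the last term is the volume contributed by $1-\eta$, and
\[\mathcal M_\delta=-\int_{\B}\mcf[w]\cdot\nabla\eta-\frac1n\Big[\int_M(1-\eta)|u|^p-\int_{\Sn}(1-\eta)\Big]=O_\delta(\ep^n).\]
The Taylor remainders of order $j$ of $\fl$ and $\fb$ are $O(s^{j\alpha}/r)$ and $O(s^{j\alpha})$, respectively. They are integrated by means of
\begin{equation}\label{eq:int}
\int_{\B}\eta\,\frac{s^b}{r}\,dy+\int_{\Sn}\eta\,s^b\le C\ep^n\int_\ep^{2\delta}t^{b-n-1}dt.
\end{equation}
We also record that
\begin{equation}\label{eq:A}
A(u)-\omega=-n\int_{\Sn}\eta\,\fb+O_\delta(\ep^n).
\end{equation}

\section{The strict inequality over scalar-flat conformal classes}\label{sec:proof}
\subsection{The local case}
\begin{prop}\label{prop:local}
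If {\rm(I)} holds at some point of $M$, then \eqref{eq:hwy} holds.
\end{prop}

\begin{proof}
Let $Q(k,v)=\int_{\B}\fl_2+\int_{\Sn}\fb_2$.

\step{Step 1: The second variation.} Call a smooth pair $(k,v)$ on $\overline{\B}$ \emph{compatible} if $\Delta\beta=\frac1{2n}\pa_i\pa_jk_{ij}$. Solving a Dirichlet problem shows that such a pair is the velocity of a curve of scalar-flat metrics $g_t=(1+v_t)^{2/\sigma}e^{k_t}$ through the Euclidean metric. By \eqref{eq:linpart}, along every such curve
\[\Vol(g_t)-\frac\omega N-\frac{\mathrm{Area}(g_t)-\omega}{n}=t^2Q(k,v)+O(t^3),\qquad\frac{d}{dt}\Big|_{t=0}\mathrm{Area}(g_t)=-n\int_{\Sn}\fb_1.\]
Pull back $g_t$ by the flow of a field $Y$ tangent to $\Sn$. We see that the change
\begin{equation}\label{eq:gauge}
(k,\beta)\mapsto(k+\mcd Y,\ \beta+\tfrac1N\dv Y)
\end{equation}
preserves compatibility, $Q$, and $\int_{\Sn}\fb_1$.

Now suppose that $h$ is trace-free, $\dv h=0$, and $h\nu=h_{\nu\nu}\nu$ on $\Sn$. For a metric with determinant $1$,
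\[R=-\pa_i\pa_jg^{ij}+\tfrac14g^{ij}\pa_ig^{kl}\pa_jg_{kl}-\tfrac12g^{ij}\pa_ig^{kl}\pa_kg_{jl}.\]
This gives $R_{e^{th}}=-\frac{t^2}{4}|\nabla h|^2+O(t^3)$. Hence, for harmonic $\beta$,
\begin{align*}
\fl_2&=\tfrac{N(N+2)}{4}\beta^2-w\,\pa_i(h_{ij}\pa_j\beta)+\tfrac1{8n}w|\nabla h|^2,\\
\fb_2&=-\tfrac N4\beta^2+\tfrac12\beta h_{\nu\nu}-\tfrac1{8n}h_{\nu\nu}^2.
\end{align*}
The middle term of $\fl_2$ integrates to $-\int_{\Sn}\beta h_{\nu\nu}$. Let $\beta_h$ be harmonic with boundary value $-h_{\nu\nu}/N$. Then
\begin{equation}\label{eq:sos}
Q(h,\sigma\beta_h)=\frac1{8n}\int_{\B}w|\nabla h|^2+\frac{N-2}{8nN}\int_{\Sn}h_{\nu\nu}^2+\frac{N(N+2)}{4}\int_{\B}\beta_h^2.
\end{equation}
Moreover, $\int_{\Sn}\fb_1(h,\sigma\beta_h)=0$, because $\int_{\Sn}h_{\nu\nu}=\int_{\B}\dv(hy)=0$.

\step{Step 2: The correction.} Extend $\tilde k=\zeta\bar k$ by zero to $\overline{\B}$. With $\tilde r=r+\ep$, we have $|\nabla^j\tilde k|\le C\ep^d\tilde r^{-d-j}$, and $1\le d<n$. Lemma \ref{lem:ck}(b) gives a tangent field $Y$ such that $h=\tilde k-\mcd Y$ is as in Step 1, and $\nabla Y$ obeys the same bounds as $\tilde k$. So does $\beta_h$, by the Poisson formula, $d<n$, and Schauder estimates. Put
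\[v_1=\sigma\big(\beta_h+\tfrac1N\dv Y\big).\]
By \eqref{eq:gauge}, the pair $(\tilde k,v_1)$ is compatible and $\int_{\Sn}\fb_1(\tilde k,v_1)=0$. By \eqref{eq:sos} and Lemma \ref{lem:ck}(c),
\[Q(\tilde k,v_1)\ge c\int_{\B}\frac{|h|^2}{r}\,dy.\]

Let $D_\lambda=\{\lambda<|x|<2\lambda,\ x_N>0\}$ with $\ep\le\lambda\le\lambda_0$. On $D_\lambda$, the measure $dy/r$ is comparable to $(\ep/\lambda)^n\lambda^{-N}dx$. By the conformal invariance of $\mcd$, the tensor $h$ corresponds there to $k-\mcd Y'$, where $Y'$ is tangent to $\{x_N=0\}$. Since $\lambda^{-d}k(\lambda\,\cdot)\to k^{(d)}$, Lemma \ref{lem:ck}(a) shows that $D_\lambda$ contributes at least $c(\ep/\lambda)^n\lambda^{2d}$ if $\lambda_0$ is small. Summing over dyadic $\lambda$, we get
\[Q(\tilde k,v_1)\ge c\,I_\ep,\qquad I_\ep=\begin{cases}\ep^{2d}&\text{if }2d<n,\\ \ep^n|\log\ep|&\text{if }2d=n.\end{cases}\]

\step{Step 3: The test function.} Let $\tilde u=U(1+\zeta_{1/2}v_1)$. Compatibility cancels the linear terms, so $L_g\tilde u=U\,O'(s^{2d-2})$. Let $u_\ep=U(1+v)$ solve $L_gu_\ep=0$ with $u_\ep=\tilde u$ on $M$. We have $2d\ge d+\frac12$ and $d+\frac12<n$. Lemma \ref{lem:lin} with $b=2-N+d+\frac12$ therefore gives
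\[v=\zeta_{1/2}v_1+O'(s^{d+1/2}).\]

Apply \eqref{eq:id} with $\delta=\frac14$. The part of $Q(\tilde k,v_1)$ coming from $\{\eta\ne1\}$ is $O(\ep^n)$. By \eqref{eq:int},
\[\mce(u_\ep)=Q(\tilde k,v_1)+O\Big(\ep^n+\ep^n\int_\ep^1t^{2d-n-\frac12}dt\Big)\ge(c-o(1))I_\ep.\]
In the same way, \eqref{eq:A} and $\int_{\Sn}\fb_1(\tilde k,v_1)=0$ give $A(u_\ep)-\omega=O(\ep^{d+1/2})$. Thus \eqref{eq:crit} holds.
\end{proof}

\subsection{The global case}
Assume (II) at $\xi_0$, and let $\alpha=\frac n2+\frac14$. Then $d\ge2$, $\alpha\le d$, and $\alpha<n$. Call a positive function $f$ on $M\setminus\{\xi_0\}$ \emph{admissible} if $f=s_0^{2-N}(1+O'(s_0^\alpha))$. By Lemma \ref{lem:lin} and the maximum principle, $f$ extends uniquely to a positive solution
\[u=s_0^{2-N}(1+v),\qquad v=O'(s_0^\alpha),\]
of $L_gu=0$ on $\ox\setminus\{\xi_0\}$. Transport $k$ and $v$ to the coordinates $z=x/|x|^2$, and set
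\[\mu_\delta(g,f)=-\int_{z_N>0}\mcf[z_N]\cdot\nabla\zeta_\delta\,dz-\frac1n\Big[\int_M(1-\zeta_\delta)f^p-\int_{z_N=0}(1-\zeta_\delta)\,dz'\Big].\]
This quantity involves $g$ and $u$ only away from $\xi_0$.

\begin{lemma}\label{lem:mass}
The limit $\mu(g,f)=\lim_{\delta\to0}\mu_\delta(g,f)$ exists, and $|\mu-\mu_\delta|\le C\delta^{1/2}$. If $u_\ep=U(1+O'(s^\alpha))$ are solutions with $(2\ep)^{-\sigma}u_\ep\to f$ on $M\setminus\{\xi_0\}$, then
\[\mce(u_\ep)=(2\ep)^n(\mu(g,f)+o(1)).\]
If $\mu(g,f)>0$ for some admissible $f$, then \eqref{eq:hwy} holds.
\end{lemma}

\begin{proof}
Such solutions exist: apply Lemma \ref{lem:lin} with the boundary values $U(1+(1-\zeta_\ep)v)$. For any such family, the uniqueness in that lemma gives $(2\ep)^{-\sigma}u_\ep\to u$ smoothly away from $\xi_0$. Also, $(y+e_N)/(2\ep)\to z$ and $w/(2\ep)\to z_N$. Hence $(2\ep)^{-n}\mathcal M_\delta\to\mu_\delta$. By \eqref{eq:id} and \eqref{eq:int} with $b=2\alpha$,
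\[\limsup_{\ep\to0}\big|(2\ep)^{-n}\mce(u_\ep)-\mu_\delta\big|\le C\delta^{1/2}.\]
This proves the first two assertions. Finally, \eqref{eq:A} gives $(A(u_\ep)-\omega)^2=O(\ep^{2\alpha})=o(\ep^n)$, so \eqref{eq:crit} holds if $\mu>0$.
\end{proof}

Lemma \ref{lem:lin} also gives a unique solution
\[\mcp_g=\zeta\,x_N|x|^{-N}+O'(s_0^{\alpha-n})\]
of $L_g\mcp_g=0$ that vanishes on $M\setminus\{\xi_0\}$. Near $\xi_0$ the error term is $O(x_N|x|^{\alpha-N})$. So $\mcp_g>0$ in $X$ by the maximum principle. By the Hopf lemma, the boundary function $f_g=|\nabla\mcp_g|^{(N-2)/N}$ is admissible.

\begin{lemma}\label{lem:pos}
We have $\mu(g,f_g)\ge0$.
\end{lemma}

\begin{proof}
\textsc{Step 1: The flat case.} Suppose that $k=0$ for $|x|\le\delta$, and let $\eta=\zeta_\delta$. The Green's function with pole $\ep e_N$ is
\[G_\ep=\eta\big(|x-\ep e_N|^{2-N}-|x+\ep e_N|^{2-N}\big)+\ep H_\ep,\]
where $H_\ep$ vanishes on $M$ and is bounded in $C^\infty(\ox)$. Its constant term at the pole is thus $a=-(2\ep)^{2-N}+O(\ep^2)$. Moreover, $G_\ep/(4\sigma\ep)\to\mcp_g$ away from $\xi_0$, and $|\nabla G_\ep|=4\sigma\ep s^{-N}(1+O'(s^N))$ on $M$.

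Let $u_\ep=U(1+v)$ be the solution with boundary value $(2\ep)^\sigma(|\nabla G_\ep|/(4\sigma\ep))^{(N-2)/N}$. By Lemma \ref{lem:lin}, it is a family as in Lemma \ref{lem:mass} for $f_g$. At the pole, $U=(2\ep)^{-\sigma}$ and $y=0$. So Proposition \ref{prop:green} reads
\begin{equation}\label{eq:v0}
(1+v|_{y=0})^2\ge(1-C\ep^N)(A(u_\ep)/\omega)^{2/p}.
\end{equation}

The function $\psi=\eta(1+v)$ is harmonic in $y$ outside $\{r\le C\ep\}$, and $|\Delta\psi|\le C\ep^{-2}$. Let $\Gamma$ be the radial solution of $\Delta\Gamma=1-|\B|\delta_0$ vanishing on $\Sn$. Its gradient also vanishes on $\Sn$, so $\Gamma=O(w^2)$ near $\Sn$. Consequently,
\[\int_{\B}\psi-|\B|\psi(0)=\int_{\B}\Gamma\Delta\psi=O(\ep^N).\]
Jensen's inequality and \eqref{eq:v0} give
\[V(u_\ep)\ge\int_{\B}\psi^q\ge\frac\omega N\Big(\frac{A(u_\ep)}{\omega}\Big)^{N/n}-C\ep^N.\]
By convexity, $\mce(u_\ep)\ge-C\ep^N$. Hence $\mu(g,f_g)\ge0$.

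\step{Step 2: The general case.} Let $g_\lambda$ be obtained by replacing $k$ with $(1-\zeta_\lambda)k$. These tensors are $O'(s_\ep^d)$ uniformly for $\ep\le\lambda$. Since $d\ge2$, the metrics $g_\lambda$ converge to $g$ in $C^1$ and are bounded in $C^2$. It follows that $\lambda_1(L_{g_\lambda})\to\lambda_1(L_g)$. The constants in Lemma \ref{lem:lin}, and hence in Lemma \ref{lem:mass} for $f_{g_\lambda}$, are therefore uniform for small $\lambda$.

By compactness and uniqueness, $\mcp_{g_\lambda}$, $f_{g_\lambda}$, and the extension of $f_{g_\lambda}$ converge smoothly away from $\xi_0$ to the corresponding objects for $g$. Step 1 then gives
\[\mu_\delta(g,f_g)=\lim_{\lambda\to0}\mu_\delta(g_\lambda,f_{g_\lambda})\ge-C\delta^{1/2}.\]
Let $\delta\to0$.
\end{proof}

\begin{prop}\label{prop:rigid}
If $\mu(g,f)\le0$ for all admissible $f$, then $\ox\setminus\{\xi_0\}$ is conformally diffeomorphic to the closed Euclidean half-space.
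\end{prop}

\begin{proof}
\textsc{Step 1: The static equation.} Let $S$ be a symmetric trace-free field of endomorphisms with compact support in $X$. For small $t$, the metric $g_t=g(e^{tS}\cdot,\cdot)$ again satisfies (II) in the same chart. Let $u_t$ and $u_t+\varphi_t$ be the extensions of $f_t=f_{g_t}$ for $g_t$ and $g$, respectively. By uniqueness, $\varphi_t$ is the smooth solution of
\[L_g\varphi_t=(L_{g_t}-L_g)u_t\ \text{ in }X,\qquad\varphi_t=0\ \text{ on }M.\]
Write $\varphi_t=b_tx_N+O(|x|^2)$. Green's formula gives $\int_X\mcp_gL_g\varphi_t\,dv_g=\frac\omega2b_t$.

For small $\delta$, the quantities $\mu_\delta(g,f_t)$ and $\mu_\delta(g_t,f_t)$ differ only through $\beta$. The difference in $\beta$ is $\sigma^{-1}b_tz_N|z|^{-N}+O(|z|^{-N})$. The difference in $\mcf[z_N]$ is therefore $-N\sigma^{-1}b_tz_N^2z|z|^{-N-2}+O(|z|^{-N})$. Integrating, we find
\[\mu(g,f_t)-\mu(g_t,f_t)=\frac{\omega b_t}{2\sigma}=\frac1\sigma\int_X\mcp_g(L_{g_t}-L_g)u_t\,dv_g.\]
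The left side is nonpositive, by hypothesis and Lemma \ref{lem:pos}. As $t\to0$, $u_t$ converges smoothly away from $\xi_0$ to the extension $u$ of $f_g$. Dividing by $t$ of either sign, we get $\int_X\mcp_g\frac{d}{dt}\big|_{t=0}(L_{g_t}u)\,dv_g=0$.

Let $\hg=u^{2/\sigma}g$ and $W=\mcp_g/u$. Then $R_{\hg}=0$ and $\Delta_{\hg}W=0$. The last identity says that $\int W\dot R\,dv_{\hg}=0$ for all trace-free variations of $\hg$ with compact support. Hence
\[\nabla^2W=W\Ric\qquad\text{for the metric }\hg.\]
On the boundary, $W=0$ and $|\nabla W|_{\hg}=|\nabla\mcp_g|/f_g^{N/(N-2)}=1$. In particular, the boundary is totally geodesic. At infinity, $\hg=|dz|^2+O(|z|^{-\alpha})$ and $W=z_N+o(|z|)$.

\step{Step 2: Volume comparison.} We run the Bishop--Gromov argument for the measure $W\,dv_{\hg}$. Fix $o\in M\setminus\{\xi_0\}$, and let $t$ be the $\hg$-distance from $o$. As the boundary is totally geodesic, minimizing geodesics from $o$ to interior points meet it only at $o$. Let $J(t,\theta)$ be the volume density in polar coordinates, for $\theta_N>0$, set to zero after the cut time. Before the cut time,
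\[(\log WJ)''=-|\nabla^2t|^2-(W'/W)^2\le-\tfrac1N\big((\log WJ)'\big)^2,\]
because the two Ricci terms cancel. So $(WJ)^{1/N}$ is concave there, and $WJ/t^N$ is nonincreasing with initial value $\theta_N$.

On the other hand, the asymptotics of $\hg$ and $W$ give
\[\lim_{T\to\infty}T^{-N-1}\int_{B(o,T)}W\,dv_{\hg}=\int_{\B\cap\{z_N>0\}}z_N\,dz.\]
This forces $WJ=\theta_Nt^N$ for a.e. $\theta$ and all $t$. Hence all these geodesics are rays. Equality in the Cauchy--Schwarz inequality then gives $\nabla^2t=t^{-1}(\hg-dt^2)$. Thus $\exp_o$ is an isometry from the Euclidean half-space onto $(\ox\setminus\{\xi_0\},\hg)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
Suppose that \eqref{eq:hwy} fails. By Proposition \ref{prop:local}, (II) holds at every point of $M$. By Lemma \ref{lem:mass} and Proposition \ref{prop:rigid}, for each $\xi\in M$ there is a conformal diffeomorphism $\Psi_\xi$ from $\ox\setminus\{\xi\}$ onto $\overline{\B}$ minus one boundary point.

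Take two points $\xi\ne\xi'$. By Liouville's theorem, $\Psi_\xi\circ\Psi_{\xi'}^{-1}$ is a M\"obius transformation of $\B$. After composing with it, we may assume that $\Psi_\xi=\Psi_{\xi'}$ on $X$. The two maps then glue to a conformal local diffeomorphism $\ox\to\overline{\B}$ that preserves boundaries. It is a covering, and hence a diffeomorphism.

The supremum is attained by \cite[Theorem 1.1]{HWY2} if \eqref{eq:hwy} holds, and by the flat metric otherwise. \qed

\appendix
\section{}\label{sec:app}
\subsection{Weighted elliptic estimates}
\begin{lemma}\label{lem:lin}
Fix a chart of order $d\ge1$, and let $-n<b<1$. If $F=O'(s^{b-2})$ and $f=O'(s^b)$, then the problem
\[L_g\varphi=F\ \text{ in }X,\qquad\varphi=f\ \text{ on }M\]
has a unique solution $\varphi=O'(s^b)$. For $\ep=0$, the point $\xi_0$ is omitted.
\end{lemma}

\begin{proof}
The first Dirichlet eigenvalue of the hemisphere is $n$, and $b(b+n-1)<n$. So there is $\Phi_0=|x|^b\psi(x/|x|)$ with $-\Delta\Phi_0=|x|^{b-2}$, where $\psi>0$ on the closed hemisphere and $\psi=1$ on its boundary. Since $k=O'(s)$,
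\[L_g\big(\zeta\Phi_0(x+\ep e_N)\big)\ge\tfrac12s^{b-2}-C.\]
Let $L_g\Phi_1=1$, with $\Phi_1=1-\zeta_{1/2}$ on $M$. Then $0\le\Phi_1\le Cs$, and $\Phi_1\ge c$ wherever $\zeta\ne1$. For large $C_1$, the function $\Phi=\zeta\Phi_0(x+\ep e_N)+C_1\Phi_1$ is therefore comparable to $s^b$, and $L_g\Phi\ge cs^{b-2}$.

The maximum principle gives $|\varphi|\le Cs^b$. Schauder estimates on balls of radius $cs$ give the bounds on derivatives. For $\ep=0$, existence follows by cutting off the data near $\xi_0$ and passing to the limit. Uniqueness follows by comparison with small multiples of the barrier for an exponent in $(-n,b)$.

The constants depend only on $b$, the bounds on the data and on $k$, the metric away from $\xi_0$, and the two bounds on $\Phi_1$. The latter are stable under the approximation $g_\lambda\to g$ in Lemma \ref{lem:pos}, by $W^{2,\ell}$ estimates.
\end{proof}

\subsection{The conformal Killing operator}
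For $N\ge3$, Korn's inequality $\|Y\|_{H^1}\le C(\|\mcd Y\|_{L^2}+\|Y\|_{L^2})$ holds on bounded Lipschitz domains \cite{Da}. We keep the notation $D_1$, $r$, $\tilde r$, and $w$ from above.

\begin{lemma}\label{lem:ck}
{\rm(a)} In case {\rm(I)}, $\inf\|k^{(d)}-\mcd Y\|_{L^2(D_1)}>0$, where the infimum is over $H^1$ fields tangent to $\{x_N=0\}$.

{\rm(b)} Let $1\le d<n$, and let $k$ be a smooth symmetric trace-free tensor on $\overline{\B}$ with $|\nabla^jk|\le C_j\tilde r^{-d-j}$. There is a smooth field $Y$ tangent to $\Sn$ such that $h=k-\mcd Y$ satisfies $\dv h=0$ and $h\nu=h_{\nu\nu}\nu$. Moreover, $|\nabla^{j+1}Y|\le C_j'\tilde r^{-d-j}$ for $j\ge0$, with $C_j'$ independent of $\ep$.

{\rm(c)} Every such $h$ satisfies
\[\int_{\B}\frac{|h|^2}{r}\le C\int_{\B}w|\nabla h|^2+C\int_{\Sn}h_{\nu\nu}^2.\]
\end{lemma}

\begin{proof}
(a) By Korn's inequality, the infimum is attained. Suppose that $k^{(d)}=\mcd Y$ on $D_1$. For $N\ge3$, the third derivatives of $Y$ are linear combinations of the second derivatives of $\mcd Y$. So $Y$ is a polynomial, and it is tangent to $\{x_N=0\}$. Its part of degree $d+1$ contradicts (I).

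(b) Minimize $\|k-\mcd Y\|_{L^2}$ over the tangent $H^1$ fields orthogonal to the tangent conformal Killing fields. The Euler--Lagrange equations are the stated conditions on $h$. By Korn's inequality this boundary value problem is coercive, and hence elliptic. By \cite{ADN}, $Y$ is smooth and $\|Y\|_{W^{2,\ell}}\le C_\ell\|k\|_{W^{1,\ell}}$ for $1<\ell<\infty$.

Split $k=\sum_jk_j$ into pieces supported in the regions $A_j=\{\tilde r\approx2^{-j}\}$, and let $Y_j$ correspond to $k_j$. By H\"older's inequality, the mean of $|\nabla^2Y_j|$ on $A_i$ is at most
\[C_\ell\,2^{i(d+1)}\,2^{(j-i)(d+1-N/\ell)}.\]
Since $1<d+1<N$, we may take $N/\ell<d+1$ for $j\le i$, and $N/\ell>d+1$ for $j>i$. Summing over $j$ bounds the mean of $|\nabla^2Y|$ on $A_i$ by $C2^{i(d+1)}$. Poincar\'e's inequality along the chain $A_0,\dots,A_i$ then bounds the means of $|\nabla Y|$ and $|Y|$ by $C2^{id}$. Local Schauder estimates, applied to $Y$ minus its mean on $A_i$, give the claim.

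(c) Direct computation gives
\[\dv\Big(w\,\frac{y+e_N}{r^2}\Big)=\frac{nw}{r^2}-\frac12,\qquad\dv\Big(-\frac{wy}{r}\Big)\ge\frac1r-\frac{Cw}{r^2}.\]
So a linear combination $\mathbf z$ of these two fields satisfies $|\mathbf z|\le Cw/r$ and $\dv\mathbf z\ge1/r+w/r^2-C$. Integrating $|h|^2\dv\mathbf z$ by parts and using the Cauchy--Schwarz inequality, we obtain
\[\int_{\B}\frac{|h|^2}{r}\le C\int_{\B}\big(w|\nabla h|^2+|h|^2\big).\]
The weighted Poincar\'e inequality bounds $\int|h-\bar h|^2$ by $C\int w|\nabla h|^2$, where $\bar h$ is the mean of $h$. Finally, $\int_{\B}h_{ij}=\int_{\B}\pa_l(h_{il}y_j)=\int_{\Sn}h_{\nu\nu}y_iy_j$, which controls $\bar h$.
\end{proof}

\end{document}
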